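# The Kajitani–Ueno–Miyano conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kajitani, Ueno and Miyano conjectured in 1988 that the elements of every uniformly dense matroid of rank $r$ can be ordered cyclically so that any $r$ consecutive elements form a basis. We disprove this with an outerplanar graph on 42 edges. The conjecture is known to hold when size and rank are coprime, and we show that it fails for every other value of their greatest common divisor. It also fails at every rational density in an open set of full measure. Finally, deciding whether such an ordering exists is NP-complete, even for uniformly dense simple outerplanar graphs.

## 1. Introduction

Let $M$ be a loopless matroid with $n$ elements and rank $r$. Its *density* is $n/r$. It is *uniformly dense* if $|A|/\operatorname{rank}(A)\le n/r$ for every nonempty set $A$. By Devriendt and Mulas [5, Theorem 1.1], this holds if and only if the base polytope contains $(r/n,\dots,r/n)$. Equivalently, some random basis contains all elements with equal probability. They call $M$ *strictly* uniformly dense if this point lies in the relative interior, that is, if the random basis can be chosen with full support.

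In a cyclic ordering of the elements, a *window* is a set of $r$ consecutive elements. A *cyclic base ordering* is one in which every window is a basis, and $M$ is *cyclically orderable* if it has one. These terms apply to graphs through their cycle matroids. Graphs may have parallel edges unless called simple. Taking complements shows that cyclic orderability and (strict) uniform density are preserved by duality.

A random window shows that every cyclically orderable matroid is uniformly dense. The converse is the long-standing conjecture recalled in [5].

**Conjecture** (Kajitani, Ueno and Miyano [10]). *Every uniformly dense matroid is cyclically orderable.*

### Previous results

The strongest general result is due to van den Heuvel and Thomassé [9], who proved the conjecture when $\gcd(n,r)=1$. It is also known for:

- sparse paving matroids (Bonin [3]) and all paving matroids (McGuinness [13]);
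- split matroids that are disjoint unions of bases (Bérczi, Jánosik and Mátravölgyi [1]);
- graphic matroids [4, 10] and regular matroids [2] that are disjoint unions of two bases;
- several special families of graphs [10, 12, 14].

Larson [11] recently disproved White's related conjecture on symmetric exchanges. To our knowledge, no counterexample to the conjecture above was known, for graphs or for general matroids.

### New results

**Theorem 1.** *Glue a hexagon onto each side of a heptagon. The resulting simple outerplanar graph, with 35 vertices and 42 edges, is strictly uniformly dense and is not cyclically orderable.*

The next theorem shows that the coprimality hypothesis of [9] is sharp, and that high connectivity does not rescue the conjecture.

**Theorem 2.** *Let $g\ge2$. Each of the following classes contains a uniformly dense graph that is not cyclically orderable:*

*(a) simple outerplanar graphs with $\gcd(n,r)=g$;*

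*(b) simple bipartite $(3g-1)$-connected graphs.*

**Theorem 3.** *Deciding cyclic orderability is NP-complete, even for simple, 2-connected, outerplanar, strictly uniformly dense graphs.*

Uniform density can be tested in polynomial time [5, §2.3]. Theorem 3 shows that no polynomial-time condition can replace it in a corrected conjecture, unless P = NP.

**Theorem 4.** *There is an open set $U\subset(1,\infty)$, whose complement in $(1,\infty)$ has Lebesgue measure zero, with the following property. Every rational number in $U$ is the density of a strictly uniformly dense series-parallel graph that is not cyclically orderable.*

All our counterexamples have non-integer density. We do not settle the special case of disjoint unions of bases, nor Gabow's conjecture [7] on two prescribed bases.

For Theorems 2–4 we follow [9] and represent each element by the arc of windows that contain it. The new ingredient is a rigidity lemma (Lemma 8), which forces too many elements into positions congruent modulo $\gcd(n,r)$. No proof uses a computer.

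## 2. Proof of Theorem 1

We work with the plane dual $G$. It has vertices $u,u',v_1,\dots,v_7$. For each $i$ there is one edge $e_i$ from $u$ to $v_i$, and a set $F_i$ of five parallel edges from $v_i$ to $u'$. Thus $n=42$ and $r=8$.

**Uniform density.** Choose $i$ uniformly at random, and take $e_i$ and a uniformly random edge of $F_i$. Independently for each $j\ne i$, take $e_j$ with probability $1/18$, and otherwise take a uniformly random edge of $F_j$. The result is a spanning tree, and every spanning tree can occur. Each $e_j$ has probability $\frac17+\frac67\cdot\frac1{18}=\frac4{21}$. Each edge of $F_j$ has probability $\frac15\left(1-\frac1{21}\right)=\frac4{21}$. So $G$ is strictly uniformly dense.

**No ordering exists.** Suppose $G$ has a cyclic base ordering, with positions in $\mathbb Z_{42}$. Every window contains at most one edge of $F_i$ and at least one edge at $v_i$. Hence cyclically consecutive edges of $F_i$ are at distance at least 8, and at distance exactly 8 unless $e_i$ lies between them. The five distances are therefore $8,8,8,8,10$. So $F_i$ occupies positions
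$$z_i,\ z_i+8,\ z_i+16,\ z_i+24,\ z_i+32$$
for some $z_i$, and $e_i$ lies strictly between $z_i-10$ and $z_i$.

In particular, each $F_i$ lies in one parity class. Some class contains four of them, say $F_1,\dots,F_4$, and these fill 20 of its 21 positions. Rotate so that the remaining position is $0$. The nonzero even positions are $8\cdot1,\,8\cdot2,\dots,8\cdot20$, and $F_1,\dots,F_4$ cut this list into four consecutive blocks. Thus $\{z_1,\dots,z_4\}=\{8,6,4,2\}$, and $e_1,\dots,e_4$ all lie in $[-7,7]$.

The window $[1,8]$ contains four edges of $F_1\cup\dots\cup F_4$, together with an edge at each of $v_5,v_6,v_7$. So it contains at most one of $e_1,\dots,e_4$. The same holds for $[-8,-1]$. Counting position $0$ as well, at most three of $e_1,\dots,e_4$ lie in $[-8,8]$, a contradiction. ∎

## 3. Trees, schedules and rigidity

### 3.1 Graphs from trees

Let $p,q$ be coprime positive integers. A *$(p,q)$-tree* is a finite tree $T$ with bipartition $(X,Y)$ and positive edge weights $f$ that sum to $p$ at each vertex of $X$ and to $q$ at each vertex of $Y$. We call vertices of $X$ *slots* and vertices of $Y$ *elements*. Since $p|X|=q|Y|$, there is an integer $g$ with
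$$n:=|Y|=gp,\qquad r:=|X|=gq.$$
Removing leaves one at a time shows that edge weights on a tree are determined by their vertex sums, and that $f$ is integral.

Suppose $p>q$, and root $T$ at a slot. Every slot has degree at least two, so it has a child. Define two-terminal graphs $N_v$ recursively:

- For an element $y$, let $N_y$ be the series composition of one edge, named $y$, followed by the graphs $N_x$ of its children.
- For a slot $x$, let $N_x$ be the parallel composition of the graphs $N_y$ of its children.

Let $G(T)$ be the graph of the root. It is series-parallel and has edge set $Y$.

**Lemma 5.** *A set $B\subseteq Y$ is a spanning tree of $G(T)$ if and only if $X\cup B$ is the vertex set of a matching in $T$. The graph $G(T)$ has rank $r$ and is strictly uniformly dense.*

*Proof.* Call a set *matchable* if it is the vertex set of a matching in $T$. Let $V_v$ be the set of descendants of $v$, including $v$, that lie in $X\cup B$. Say that $N_v$ is *joined* if $B$ restricts to a spanning tree of it. Say that it is *split* if $B$ restricts to a spanning forest with two components, one containing each terminal.

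A parallel composition is split exactly when all its parts are split. It is joined exactly when one part is joined and the rest are split. For series compositions the two words are interchanged. Induction now gives:

- For a slot $x$, $N_x$ is joined iff $V_x$ is matchable, and split iff $V_x-x$ is matchable.
- For an element $y$, $N_y$ is joined iff $y\in B$ and $V_y-y$ is matchable, and split iff $V_y$ is matchable.

At the root this is the first assertion, and the rank is $|X|=r$.

Let $Q$ be the polytope of nonnegative edge weights on $T$ with sum $1$ at each slot and at most $1$ at each element. As $T$ is bipartite, the vertices of $Q$ are the matchings covering $X$. Taking sums at the elements therefore maps $Q$ linearly onto the base polytope. The point $f/p$ satisfies all the inequalities strictly, so it lies in the relative interior of $Q$. Hence its image $(q/p,\dots,q/p)$ lies in the relative interior of the base polytope. ∎

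In particular, these graphic matroids are also transversal.

**Outerplanar duals.** Suppose every element has degree at most two and every slot has degree at least three. Take a polygon for each slot, with one side for each adjacent element, and glue together sides with the same name. This gives a simple 2-connected outerplanar graph $O(T)$. Its plane dual has one vertex for each slot and one for the outer face, and is exactly $G(T)$.

### 3.2 Schedules

For $0<\ell<N$, the *arc* $[z,z+\ell)\subset\mathbb Z_N$ is the set $\{z,\dots,z+\ell-1\}$. It has *start* $z$ and *length* $\ell$. We use the same words for intervals of $\mathbb Z$. The *residue* of an arc or interval is its start modulo $g$; the modulus $N$ will always be a multiple of $g$.

A *schedule* of a $(p,q)$-tree assigns a set $I_v$ to each vertex and a set $D_e$ to each edge, so that the sets $D_e$ of the edges at $v$ partition $I_v$. We use two kinds.

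- In a *circular* schedule (for $p>q$), $I_x=\mathbb Z_n$ for each slot, and $I_y$ is an arc of length $r$ for each element.
- In a *linear* schedule, each $I_v$ is an interval of $\mathbb Z$, of length $gp$ for a slot and $gq$ for an element.

In both cases $|D_e|=gf(e)$, since edge weights are determined by their vertex sums. The start and residue of a vertex are those of its arc or interval.

**Lemma 6.** *$G(T)$ is cyclically orderable if and only if $T$ has a circular schedule in which the elements have distinct starts. In such a schedule, exactly $p$ elements have each residue.*

*Proof.* Given a bijection $\pi:Y\to\mathbb Z_n$, put $I_y=[\pi(y),\pi(y)+r)$. The window ending at $t$ is $W_t=\{y:t\in I_y\}$. By Lemma 5, all windows are bases if and only if for each $t$ there is a matching $\mu_t$ with vertex set $X\cup W_t$. Such matchings correspond to schedules through $D_e=\{t:e\in\mu_t\}$. The last assertion holds because $n/g=p$. ∎

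Suppose $p=mq+1$. A *notched element* is an element $y$ whose only child is a slot $x$, where the children of $x$ are $m$ leaves. These leaves form its *bundle*. The weights are $q$ on the leaf edges, $1$ on $yx$, and $q-1$ on the edge from $y$ to its parent. In a circular schedule we call $D_{yx}$ the *notch* of $y$.

**Lemma 7.** *A notch is an arc of length $g$, and every element of the bundle has the same residue as the notch.*

*Proof.* The notch has $g$ points, and it is the complement of the $m$ disjoint arcs of the bundle. It lies in $I_y$, which has length $r$. No arc of length $r$ fits inside $I_y$ between two points of the notch, so the notch is an arc. Its complement is tiled by the arcs of the bundle, and $g$ divides $r$. ∎

### 3.3 The rigidity lemma

**Lemma 8.** *Let $h,r,N$ be positive multiples of $g$ with $4h\le r<N$. Let $I_1,\dots,I_k\subset\mathbb Z_N$ be arcs of length $r$, and let $J$ be empty or an arc of length $r$. Suppose that sets $H_i\subseteq I_i$, called holes, satisfy the following.*

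*(i) Each nonempty $H_i$ has $h$ points. It is either an arc or is contained in a subarc of $I_i$ of length at most $r-4h$.*

*(ii) The sets $I_i\setminus H_i$ are pairwise disjoint and cover $\mathbb Z_N\setminus J$.*

*Then there are a residue $c$ and pairwise disjoint groups, each consisting of one or two indices of nonempty holes, such that:*

*(a) the holes in each group are disjoint, and their union is an arc of residue $c$;*

*(b) for all but at most six indices $i$, the arc $I_i$ has residue $c$, and $i$ belongs to a group if $H_i\neq\emptyset$.*

*If $J=\emptyset$, there are no exceptions in (b).*

*Proof.* Take all lifts of the arcs and their holes to $\mathbb Z$. For this proof, index the lifted intervals by $\mathbb Z$ in order of their starts.

By (ii), the intersection of two intervals lies in the union of their holes, so it has at most $2h$ points. Consecutive starts therefore differ by at least $r-2h\ge r/2$, and non-consecutive intervals are disjoint. Put $O_i=I_i\cap I_{i+1}$. Then $O_{i-1}$ and $O_i$ are disjoint initial and final segments of $I_i$, each with at most $2h$ points.

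Let $K=\mathbb Z$ if $J=\emptyset$, and otherwise let $K$ be one lift of the arc $\mathbb Z_N\setminus J$. The indices $i$ with $I_i\subseteq K$ are consecutive.

*Claim: if $I_i\subseteq K$, then $H_i\subseteq O_{i-1}$ or $H_i\subseteq O_i$.*

Each point of $H_i$ is covered by another interval, so $H_i\subseteq O_{i-1}\cup O_i$. Suppose $H_i$ meets both sets. At least $r-4h$ points lie between them, so by (i) $H_i$ is an interval. It follows that $O_{i-1}\cup O_i=I_i$, and so $|O_i|\ge r-2h\ge2h$. Since $O_i\subseteq H_i\cup H_{i+1}$, this forces $O_i=H_i\cup H_{i+1}$. Then $H_i$ misses $O_{i-1}$, a contradiction. This proves the claim.

Now suppose $I_i,I_{i+1}\subseteq K$. There is no gap between them, and $H_i\cap H_{i+1}=\emptyset$, since otherwise a point of $K$ would be uncovered. By the claim, each of $H_i,H_{i+1}$ is contained in $O_i$ or disjoint from it. So $O_i$ is a disjoint union of zero, one or two nonempty holes. The starts of $I_i$ and $I_{i+1}$ differ by $r-|O_i|$, which is a multiple of $g$.

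Thus all intervals inside $K$ have one residue $c$, and so do the nonempty overlaps between them. The holes making up these overlaps, taken modulo $N$, define the groups. Statement (b) holds for every interval inside $K$, except possibly the first and the last when $J\ne\emptyset$.

Finally, the intervals meeting a fixed lift of $J$ have their starts among $2r-1$ consecutive integers. These starts are at least $r/2$ apart, so there are at most four of them. Every other arc has a lift inside $K$. This gives at most six exceptions. ∎

If all nonempty holes are arcs, (a) implies that every hole in a group has residue $c$.

## 4. Proof of Theorem 2

**(a)** Put $q=4$, $m=3g-1$ and $k=4g-1$, so that $p=mq+1=3k$. Let $T$ consist of a root slot with $k$ notched children. The weights at the root sum to $k(q-1)=p$, so $T$ is a $(p,q)$-tree. It has $r=k+1=4g$ slots, and hence $\gcd(n,r)=g$.

Consider any circular schedule. Apply Lemma 8 to the arcs of the root's children, with the notches as holes, $h=g$ and $J=\emptyset$. All these arcs and notches have one residue. By Lemma 7, so do all $n$ elements. Since $g\ge2$, Lemma 6 shows that $G=G(T)$ is not cyclically orderable. It is uniformly dense by Lemma 5.

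Its dual $O(T)$ is a $(4g-1)$-gon with a $3g$-gon glued onto each side. As $\gcd(n,n-r)=g$, this proves (a).

**(b)** The graph $G$ has vertices $u,u',v_1,\dots,v_k$, with one edge $uv_i$ and $m$ edges $v_iu'$ for each $i$. The complete bipartite graph $K=K_{m+1,mk}$ has density
$$\frac{(m+1)mk}{m+mk}=\frac{(m+1)k}{k+1}=\frac nr.$$
It is edge-transitive, so its uniform spanning tree contains each edge with probability $r/n$.

Form $\widehat G$ by replacing $u'$ with $K$, joining each $v_i$ to $m$ distinct vertices on the smaller side of $K$. This graph is simple and bipartite. It is $m$-connected, because it arises from $K$ by successively adding vertices with at least $m$ neighbours. Contracting $K$ gives $G$, so the union of a spanning tree of $K$ and a spanning tree of $G$ is a spanning tree of $\widehat G$. Choosing both at random shows that $\widehat G$ is uniformly dense, with density $n/r$.

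Suppose $\widehat G$ has a cyclic base ordering. On average a window contains $|E(K)|\,r/n=\operatorname{rank}(K)$ edges of $K$, and no window contains more. So every window consists of a spanning tree of $K$ and a spanning tree of $G$. Deleting $E(K)$ from the ordering then gives a cyclic base ordering of $G$, a contradiction. ∎

## 5. Proof of Theorem 3

Membership in NP is clear. We reduce from 3-PARTITION. Its input consists of positive integers $B,w_1,\dots,w_{3k}$ with $B/4<w_i<B/2$ and $\sum w_i=kB$. It asks whether the indices can be partitioned into $k$ triples, each of weight $B$. This problem is NP-complete even when the numbers are written in unary [8].

### The construction

Put
$$q=30B,\qquad m=q+2k,\qquad p=mq+1,\qquad \ell_0=q-1,\qquad \ell_i=30w_i\quad(1\le i\le3k).$$
For $0\le i\le 3k$, *gadget $i$* consists of an element $y_i$ whose only child is a slot $x_i$. The slot $x_i$ has $m$ children, of which $\ell_i-1$ are notched elements and the rest are leaves. Give $y_ix_i$ weight $\ell_i$. The weights at $x_i$ then sum to
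$$(\ell_i-1)(q-1)+(m-\ell_i+1)q+\ell_i=p.$$

Join each $y_i$ to a root slot by an edge of weight $q-\ell_i>0$. Give the root $m-2k$ further children, all leaves. The weights at the root sum to $1+2kq+(m-2k)q=p$.

This is a $(p,q)$-tree $T$. It has $1+\sum_{i\ge0}\ell_i=(k+1)q$ slots, so
$$g=k+1,\qquad r=gq,\qquad n=mr+g.$$
The graph $O(T)$ can be built in polynomial time. It is simple, 2-connected, outerplanar and strictly uniformly dense. By duality, it suffices to show that $G(T)$ is cyclically orderable exactly when the required partition exists.

### An ordering gives a partition

Take a circular schedule with distinct starts. Apply Lemma 8 to the children of $x_i$, with $h=g$ and $J=I_{y_i}$. The holes are the notches, and the leaves have empty holes. By Lemma 7, at least $\ell_i-7$ of the bundles in gadget $i$ lie in a common residue class $c_i$.

A residue class has $mq+1$ elements, so it contains at most $q$ bundles. Hence
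$$\sum_{i:\,c_i=c}(\ell_i-7)\le q\qquad\text{for every residue }c.\tag{1}$$

No $i\ge1$ has $c_i=c_0$, since $(q-8)+23>q$. No four indices $i\geq1$ share a residue, since their weights sum to at least $B+1$ and $30(B+1)-28>q$. So each of the $k$ residues other than $c_0$ is taken by exactly three indices.

By (1), the weight $w$ of each of these triples satisfies $30w-21\le30B$, so $w\le B$. The total weight is $kB$, so every triple has weight exactly $B$.

### A partition gives an ordering

We first show how to schedule a single gadget.

*Claim: let $H_i=[z,z+g\ell_i)$ be any arc of length $g\ell_i$. The part of $T$ strictly below $y_i$ can be scheduled with $D_{y_ix_i}=H_i$ so that its $m\ell_i$ elements have starts*
$$z+g\ell_i+jr\qquad(0\le j<m\ell_i).\tag{2}$$

To see this, tile the complement of $H_i$ by consecutive arcs $D_{x_iy}$, one for each child $y$ of $x_i$. Use length $r$ for a leaf and length $r-g$ for a notched element. The lengths sum to $n-g\ell_i$, as required. If the arc of a notched child starts at $s$, put $I_y=[s,s+r)$ and let the notch be its last $g$ points. Give its bundle the starts $s+r,\dots,s+mr$. The next child then starts at $s+r-g\equiv s+(m+1)r\pmod n$. So the starts form one progression with difference $r$, which proves the claim.

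Since $mr\equiv-g\pmod n$, the next term of the progression (2) would be $z$.

It remains to choose arcs $I_{y_i}\supseteq H_i$ so that the sets $I_{y_i}\setminus H_i$ and the arcs of the root's leaves partition $\mathbb Z_n$, and so that all starts are distinct.

Number the triples $c=1,\dots,k$. Let triple $c$ be $\{\alpha,\beta,\gamma\}$, so that $\ell_\alpha+\ell_\beta+\ell_\gamma=q$. Put $s=(2c-1)r$ and $z=s-g\ell_\alpha-c$, and set
$$I_{y_\alpha}=[s-r,s),\qquad I_{y_\gamma}=[s,s+r),\qquad I_{y_\beta}=[z,z+r).$$
Cut $I_{y_\beta}$ into consecutive arcs $H_\alpha,H_\beta,H_\gamma$ of lengths $g\ell_\alpha,g\ell_\beta,g\ell_\gamma$. Since $0<c<g$, we have $H_\alpha\subseteq I_{y_\alpha}$ and $H_\gamma\subseteq I_{y_\gamma}$. Moreover,
$$\sum_{i\in\{\alpha,\beta,\gamma\}}\big(\mathbf 1_{I_{y_i}}-\mathbf 1_{H_i}\big)=\mathbf 1_{[s-r,\,s+r)}.$$
Hence the sets $I_{y_i}\setminus H_i$ with $i\ge1$ partition $[0,2kr)$.

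Tile $[2kr,mr)$ with the root's leaves. Put $I_{y_0}=[mr,mr+r)$ and let $H_0$ consist of its last $r-g$ points. Then $I_{y_0}\setminus H_0=[mr,n)$. Together with the claim, this completes a circular schedule.

We now list the starts.

- For triple $c$, take $y_\beta$, then the elements below $y_\gamma$, then those below $y_\beta$, then those below $y_\alpha$. By (2), their starts are $z+jr$ for $0\le j\le mq$. They have residue $-c$.
- The remaining elements are the $y_\alpha$ and $y_\gamma$ of all triples, the root's leaves, $y_0$, and the elements below $y_0$. Their starts are $jr$ for $0\le j\le mq$. They have residue $0$.

The order of $r$ in $\mathbb Z_n$ is $p=mq+1$, so each list runs through one residue class exactly once. The residues $0,-1,\dots,-k$ are distinct modulo $g$. Thus all starts are distinct, and Lemma 6 gives a cyclic base ordering. ∎

## 6. Proof of Theorem 4

We show that an obstruction at one stage of the Euclidean algorithm for $p/q$ propagates back to $p/q$. We then construct an obstruction from a fixed block of partial quotients.

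A linear schedule is *spread* if every residue modulo $g$ occurs among its vertices. An $(a,b)$-tree is *obstructed* if it has no spread linear schedule. Interchanging $X$ and $Y$ turns an obstructed $(a,b)$-tree into an obstructed $(b,a)$-tree.

**Lemma 9.** *Let $T$ be an obstructed $(a,b)$-tree. Form $T^+$ by attaching a new leaf $x'$ to each slot $x$, with weight $b$. Then $T^+$ is an obstructed $(a+b,b)$-tree, and $G(T^+)$ is not cyclically orderable.*

*Proof.* Clearly $T^+$ is an $(a+b,b)$-tree with the same value of $g$.

Suppose $T^+$ has a spread linear schedule. Let $L_x$ and $R_x$ be the parts of $I_x$ to the left and right of $I_{x'}$. For an edge $xy$ of $T$, the set $D_{xy}$ lies in $I_y$, which has the same length as $I_{x'}$. So $D_{xy}$ lies entirely in $L_x$ or entirely in $R_x$. It follows that $|L_x|$ is a multiple of $g$, so $x'$ has the same residue as $x$. Thus all residues occur on $T$.

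Put $\sigma(xy)=gb$ if $D_{xy}\subseteq R_x$, and $\sigma(xy)=0$ otherwise. For fixed $x$, the sets $D_{xy}-\sigma(xy)$ partition the interval $J_x$ formed by the first $ga$ points of $I_x$. Since $T$ is a tree, we can choose multiples $\tau(v)$ of $g$ with $\tau(y)=\tau(x)-\sigma(xy)$ on every edge. The sets
$$J_x+\tau(x),\qquad I_y+\tau(y),\qquad D_{xy}+\tau(y)$$
form a spread linear schedule of $T$, a contradiction.

Next suppose $T^+$ has a circular schedule with distinct starts. Put $J_x=\mathbb Z_{g(a+b)}\setminus I_{x'}$. This arc has length $ga$ and the same residue as $x'$. It is partitioned by the sets $D_{xy}$ with $xy\in E(T)$. For each such edge, the set $J_x\cap I_y=I_y\setminus I_{x'}$ contains $D_{xy}$, and it is a single arc because $I_y$ and $I_{x'}$ have equal length.

Proceeding along the tree, we can therefore lift all the $J_x$ and $I_y$ to $\mathbb Z$ so that adjacent lifts agree on their common arc. This gives a spread linear schedule of $T$, again a contradiction. Lemma 6 completes the proof. ∎

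We need the following observation. The indicator of an arc or interval of residue $c$, with length divisible by $g$, can change value between $t-1$ and $t$ only if $t\equiv c\pmod g$. Consequently:

> $(*)$ If a signed sum of such indicators is constant, then so is the sum of the terms of any one residue.

In a linear schedule of an $(a,b)$-tree we have $\sum_{x}\mathbf 1_{I_x}-\sum_y\mathbf 1_{I_y}=0$. Let $X_c$ and $Y_c$ be the sets of slots and elements of residue $c$. By $(*)$ their terms sum to a constant, which is zero because the support is finite. Hence $a|X_c|=b|Y_c|$. If the schedule is spread, each $|Y_c|$ is therefore a positive multiple of $a$. As $|Y|=ga$, we obtain
$$|Y_c|=a\quad\text{for every }c.\tag{3}$$

**Lemma 10.** *Let $a=mb+d$ with $\gcd(a,b)=1$, $m\ge100$, $b\ge8$ and $b/3\le d\le b/2$. Then there is an obstructed $(a,b)$-tree.*

*Proof.* **Branches.** For $1\le j\le b$, a *$j$-branch* is a positively weighted bipartite tree, rooted at an element, with the vertex sums of an $(a,b)$-tree except that the sum at the root is $b-j$. It can be attached to a slot by an edge of weight $j$.

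Branches exist, by the north-west corner rule for transportation problems. Take the least $u\ge0$ such that $b$ divides $ua+j$. Cut the real segment $[0,ua]$ into pieces of length $a$, the slots. Cut $[-j,ua]$ into pieces of length $b$, the elements. Join two pieces when they overlap in positive length, and use that length as the weight. The two subdivisions have no common division point before $ua$, so the result is a tree. Its root is the first element.

**Choice of $j$.** Choose an integer $j$ with $1\le j\le b/8$ such that
$$\lambda a\not\equiv j\quad\text{and}\quad\lambda a\not\equiv 2j\pmod b\qquad\text{for all integers }1\le\lambda\le b/40.\tag{4}$$
This is possible because each $\lambda$ excludes at most two values, and $\lfloor b/8\rfloor>b/20$. Note that $j<d\le b-4j$.

**The tree.** Give a root slot children $y_1,\dots,y_{100}$, joined by edges of weight $b-j$. Give each $y_i$ one child $x_i$, joined with weight $j$. Attach to $x_i$ a $(d-j)$-branch and $m$ leaves.

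Write $a-100(b-j)=\ell b+j_0$ with $\ell\ge0$ and $1\le j_0\le b$. Attach to the root $\ell$ leaves and a $j_0$-branch, whose root we call $y_0$. The result is an $(a,b)$-tree. Suppose it has a spread linear schedule.

**Applying rigidity.** Put $H_i=D_{y_ix_i}$, a set of $gj$ points. Since $H_i\subseteq I_{y_i}$, no interval of a leaf at $x_i$ fits between two points of $H_i$. The $m$ leaves cover all but $gd$ points of $I_{x_i}$. So $H_i$ lies in a subinterval of $I_{y_i}$ of length at most $gd\le gb-4gj$.

Reduce modulo $N=ga$, which maps the root's interval bijectively onto $\mathbb Z_N$. Apply Lemma 8 to the children of the root other than $y_0$, with $r=gb$, $h=gj$, and $J$ the image of $I_{y_0}$. We obtain a residue $c$ and at least $(100-6)/2=47$ disjoint groups.

**Counting.** Fix a group of size $\varepsilon\in\{1,2\}$. The union of its holes is an arc $O\subset\mathbb Z_N$ of residue $c$ and length $\varepsilon gj$. Let $W$ be the set of vertices strictly below the elements $y_i$ of the group. On $\mathbb Z$, the contributions of the edges inside $W$ cancel, giving
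$$\sum_{x\in W\cap X}\mathbf 1_{I_x}-\sum_{y\in W\cap Y}\mathbf 1_{I_y}=\sum_{i\text{ in the group}}\mathbf 1_{H_i}.$$
Each $I_x$ covers $\mathbb Z_N$ exactly once. Hence $\mathbf 1_O+\sum_{y\in W\cap Y}\mathbf 1_{I_y}$ is constant on $\mathbb Z_N$. By $(*)$, its terms of residue $c$ sum to a constant integer $\lambda\ge1$.

Put $\nu=|W\cap Y_c|$. Summing over $\mathbb Z_N$ and dividing by $g$ gives
$$\nu b+\varepsilon j=\lambda a.$$
By (4), $\lambda>b/40$. Since $a>800$, it follows that $\nu>a/40-1/4>a/41$.

Different groups give disjoint sets $W$. So $|Y_c|>47a/41>a$, contradicting (3). ∎

**Proof of Theorem 4.** Let $U$ be the union of the open intervals of continued fractions
$$\big\{[c_0;c_1,\dots,c_{i-1},100,2,4,\theta]\;:\;\theta>1\big\},$$
over all $i\ge1$ and all positive integers $c_0,\dots,c_{i-1}$. By ergodicity of the Gauss map [6, Chapter 3], the continued fraction of almost every real number contains every finite block of positive integers. So $U$ has full measure in $(1,\infty)$.

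Let $p/q\in U$ be in lowest terms. Run the Euclidean algorithm:
$$\delta_0=p,\qquad\delta_1=q,\qquad\delta_s=c_s\delta_{s+1}+\delta_{s+2}.$$
For some $i\ge1$ we have $(c_i,c_{i+1},c_{i+2})=(100,2,4)$. Put $(a,b,d)=(\delta_i,\delta_{i+1},\delta_{i+2})$. Then $a=100b+d$, $2d<b<3d$ and $d\ge4$. Lemma 10 gives an obstructed $(a,b)$-tree.

Reversing the algorithm leads from $(a,b)$ to $(p-q,q)$ by steps of the forms $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(a+b,b)$. By symmetry and Lemma 9, there is an obstructed $(p-q,q)$-tree $T$. By Lemma 9 again, $G(T^+)$ is not cyclically orderable. It is series-parallel, and by Lemma 5 it is strictly uniformly dense with density $p/q$. ∎
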